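# The star problem and the finite power problem for traces are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is undecidable whether a finitely generated submonoid of $\{0,1\}^*\times\{0,1\}^*$ is recognizable, even when all generators but one are fixed. This settles the star problem for Mazurkiewicz traces. The same construction shows that the finite power problem is undecidable. Together with a theorem of Richomme, this determines exactly the trace monoids in which these problems are decidable. Part of the proof resembles Gimbert's shortcut method from distributed synthesis.

## 1. Introduction

Let $I$ be a symmetric irreflexive relation on a finite alphabet $A$. The *trace monoid* $\mathbb M(A,I)$ is the quotient of $A^*$ by the relations $ab=ba$ for $(a,b)\in I$. A set of traces is *recognizable* if the set of all words representing its elements is regular. Such a set is specified by an automaton for that word language.

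Recognizable sets are effectively closed under Boolean operations and product [2]. They are not closed under star: if $a$ and $b$ commute, then $\{ab\}^*$ is not recognizable. This leads to two classical questions about a given recognizable set $L$.

* **Star problem.** Is $L^*$ recognizable?
* **Finite power problem.** Does $L$ have the *finite power property*, that is, is $L^*=L^0\cup\dots\cup L^k$ for some $k$?

The first goes back to Ochmański's work in the mid-1980s; see [14]. The second was posed for free monoids by Brzozowski in 1966, and was proved decidable there by Simon [18] and Hashiguchi [5].

### Previous results

Write $C_4=\{0,1\}^*\times\{0,1\}^*$. This is the trace monoid whose graph $(A,I)$ is a 4-cycle.

* Sakarovitch [17] showed that recognizability of arbitrary *rational* sets is decidable exactly in free products of free commutative monoids. This solves the star problem in those monoids.
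* Gastin, Ochmański, Petit and Rozoy [3] solved the star problem in $A^*\times\{b\}^*$.
* Richomme [15] proved that **both problems are decidable whenever $(A,I)$ has no induced 4-cycle**.
* Métivier and Richomme [11] proved that, in every trace monoid, the star problem is decidable for sets of at most four traces, and for finite sets with at most two connected traces.
* Kirsten and Richomme [10] proved that, in each trace monoid, one problem is decidable if and only if the other is.
* Kirsten and Marcinkowski [9] proved undecidability in $C_4$ of related questions that involve a second recognizable set $R$, such as whether $R\subseteq L^*$ and whether $R\cap L^*$ is recognizable.

To our knowledge, both problems have remained open in every trace monoid with an induced 4-cycle. So has the star problem for finite sets.

### New results

**Theorem 1.** *There are a finite set $F\subseteq C_4$, a recognizable set $H\subseteq C_4$, a computable sequence $(t_n)_{n\ge0}$ in $C_4$, and a $\Sigma^0_1$-complete set $E\subseteq\mathbb N$ such that the following are equivalent for every $n$:*

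1. *$n\in E$;*
2. *$(F\cup\{t_n\})^*$ is recognizable;*
3. *$H\cup\{t_n\}$ has the finite power property.*

**Theorem 2.** *Fix a trace monoid $\mathbb M(A,I)$. Consider the star problem, the star problem for finite sets, and the finite power problem. If $(A,I)$ has an induced 4-cycle, all three are $\Sigma^0_1$-complete. Otherwise all three are decidable.*

The decidable case of Theorem 2 is Richomme's theorem. The hardness is new.

### Method

Gimbert [4] bounds the size of distributed strategies in two steps. First, a certain pattern in a concurrent execution, a "useless repetition", permits a *shortcut*. This is a cut-and-paste operation that preserves correctness and decreases duration. Second, in the games he considers, Ramsey's theorem makes that pattern unavoidable in long executions. Strategies of minimal duration are therefore bounded.

A similar scheme appears here for products of generators in a direct product of two free monoids. Such a product is an execution of two processes, one for each component. Its duration is the number of factors in which both processes move.

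Section 3 builds generators for which the patterns permitting a shortcut can be prescribed by a two-tape automaton. If these patterns are unavoidable, minimal durations are bounded and the star is recognizable. An infinite execution that avoids them makes the star non-recognizable. Sections 4 and 5 then construct patterns that are unavoidable exactly when a counter machine halts. Thus, in contrast to the computable Ramsey bound of [4], we get a bound whose existence is undecidable.

Other ingredients also have precedents. Forcing a hierarchical structure to compensate for the lack of a starting point is the idea behind the constructions of Hooper [6] and Robinson [16]. Our structure is a Toeplitz word [7]. Storing counters as prime exponents, and updating them by fractions, is due to Minsky [13] and Conway [1]. Storing a state in the position at which a word is cut is a familiar coding device; compare [8].

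## 2. Detectors

We use Mezei's theorem (see [2]): a subset of a direct product of two finitely generated free monoids is recognizable if and only if it is a finite union of sets $U\times V$ with $U,V$ regular.

A *factor* of a word is a finite contiguous subword. We write $W[1,m]$ for the prefix of length $m$ of $W=W(1)W(2)\cdots$.

A **detector** over an alphabet $\Sigma$ is a finite automaton whose transitions are labelled by pairs in $\Sigma^+\times\Sigma^+$. It has one initial state $\iota$, which no transition enters, and one final state $f\ne\iota$, which no transition leaves. It accepts the labels of the paths from $\iota$ to $f$, where labels are multiplied componentwise.

The union of detectors is formed by identifying their initial states and identifying their final states. Any regular set of nonempty words over $\Sigma\times\Sigma$, viewed as a set of pairs of equally long words, is the set accepted by some detector.

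A pair $(X,Y)$ of finite or infinite words **avoids** a detector $\mathcal D$ if $\mathcal D$ accepts no pair $(x,y)$ with $x$ a factor of $X$ and $y$ a factor of $Y$. The positions of $x$ and $y$ are unrelated. In particular, avoidance by bi-infinite words is invariant under shifting $X$ and $Y$ independently.

The detector is **unavoidable** if, for some $K\geq1$, no pair of words of length $K$ avoids it. By König's lemma, this holds if and only if no pair in $\Sigma^{\mathbb Z}\times\Sigma^{\mathbb Z}$ avoids it.

The following result is proved in Sections 4 and 5.

**Theorem 3.** *There are an alphabet $\Sigma$, an infinite word $W$ over $\Sigma$, a $\Sigma^0_1$-complete set $E$, and detectors $\mathcal D_n$ $(n\ge0)$ with the following properties.*

1. *$\mathcal D_n$ is obtained from a fixed detector by adding one transition, computable from $n$, and no states.*
2. *If $n\in E$, then $\mathcal D_n$ is unavoidable.*
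3. *If $n\notin E$, then $(W,W)$ avoids $\mathcal D_n$.*

## 3. Shortcuts

Fix a detector $\mathcal D$ over $\Sigma$. Take one extra state $z$, not belonging to $\mathcal D$, and identify all the states, including $z$, with the integers $0,\dots,r$. Let $\Gamma=\Sigma\cup\{\#\}$, where $\#$ is a new letter.

### 3.1 Encoding states

Let $G$ be the set of words
$$u=\#^{g_0}a_1\#^{g_1}a_2\cdots a_k\#^{g_k}$$
with $k\ge1$, all $a_j\in\Sigma$, $\ 0\le g_0,g_k\le r$, and $0\le g_j\le 2r$ for $0<j<k$.

The *size* of $u$ is $k$. Its *entry state* is $r-g_0$ and its *exit state* is $g_k$. The blocks $\#^{g_j}$ with $0<j<k$ are its *gaps*. A gap is *good* if its length is $r$, and *bad* otherwise. The word is *sound* if all its gaps are good, and *faulty* otherwise.

For $x\in\Sigma^+$, let $[s,x,t]$ be the sound word with entry state $s$, exit state $t$, and $a_1\cdots a_k=x$. The set $G$ is closed under concatenation, and for $u,v\in G$,
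$$uv\text{ is sound}\iff u,v\text{ are sound and }\operatorname{exit}(u)=\operatorname{entry}(v).\tag{1}$$
Moreover, $[s,x,t]\,[t,y,t']=[s,xy,t']$.

Call $u\in G$ **free** if it is faulty, or has entry state $f$, or has exit state $\iota$. Let $B$ be the finite set of free words of size at most 3.

**Lemma 4.** *Every free word is a product of words in $B$. Every faulty word is such a product with at least one faulty factor.*

*Proof.* By induction on size, it suffices to write each free word $u$ of size $k\ge4$ as a product of two free words, one of which is faulty if $u$ is.

To *cut a good gap at $s$* means to split it as $\#^s\cdot\#^{r-s}$. The left word then has exit state $s$, and the right word has entry state $s$.

* Suppose $u$ is sound. If its entry state is $f$, cut any gap at $f$. Otherwise its exit state is $\iota$; cut any gap at $\iota$.
* Suppose $u$ has a bad gap and a good gap. Cut the good gap at $f$ if it lies to the right of the bad one, and at $\iota$ if it lies to the left.
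* Suppose all gaps are bad. Split the second gap into two blocks of length at most $r$. The left word contains the first gap and the right word contains the third, so both are faulty. ∎

### 3.2 The generators

The finite set $L=L(\mathcal D)\subseteq\Gamma^*\times\Gamma^*$ consists of four kinds of generators.

* **Local:** $(u,\varepsilon)$ and $(\varepsilon,u)$, for $u\in B$.
* **Transition:** $([s,x,t],[s,y,t])$, for each transition of $\mathcal D$ from $s$ to $t$ with label $(x,y)$.
* **Clock:** $([z,a,z],[z,a,z])$, for $a\in\Sigma$.
* **Repair:** $(u,[\iota,a,f])$ and $([\iota,a,f],u)$, for faulty $u\in B$ and $a\in\Sigma$.

Let $S$ be the set of generators of the last three kinds. We call them *synchronizations*. Both components of a synchronization lie in $G$. The *duration* of a factorization over $L$ is its number of synchronizations. Put
$$H(\mathcal D)=(B^*\times B^*)\cup S .$$
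This set is recognizable. Since $L\subseteq H(\mathcal D)\subseteq L^*$, we have $H(\mathcal D)^*=L^*$.

### 3.3 Unavoidable patterns give shortcuts

**Lemma 5 (shortcut).** *Let $K\geq 1$, and suppose that no pair of words of length $K$ avoids $\mathcal D$. If $u,v\in G$ both have size at least $K+2$, then $(u,v)$ has a factorization over $L$ of duration at most $K$.*

*Proof.* If both words are faulty, Lemma 4 gives a factorization of duration 0.

Suppose that exactly one is faulty, say $u$. By Lemma 4, $u=u_0u_1u_2$ with $u_0,u_2\in B^*$ and $u_1\in B$ faulty. Since $v$ is sound and has size at least 3, we can write
$$v=[s,y_0,\iota]\,[\iota,a,f]\,[f,y_2,t],\qquad a\in\Sigma .$$
The two outer words are free, so they lie in $B^*$. Hence one repair generator, together with local generators, suffices.

Finally, suppose that $u=[s,x,t]$ and $v=[s',y,t']$ are sound. Apply the hypothesis to the letters in positions $2,\dots,K+1$ of $x$ and $y$. This gives $x=x_0x_1x_2$ and $y=y_0y_1y_2$, where all six words are nonempty, $|x_1|\le K$, and $\mathcal D$ accepts $(x_1,y_1)$. Then
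$$(u,v)=\big([s,x_0,\iota],[s',y_0,\iota]\big)\cdot\big([\iota,x_1,f],[\iota,y_1,f]\big)\cdot\big([f,x_2,t],[f,y_2,t']\big).$$
The outer pairs lie in $B^*\times B^*$ by Lemma 4. The middle pair is the product of the transition generators along an accepting path. That path has at most $|x_1|\le K$ transitions. ∎

**Proposition 6.** *If $\mathcal D$ is unavoidable, then $H(\mathcal D)$ has the finite power property and $L^*$ is recognizable.*

*Proof.* Take $K$ as in Lemma 5. If a factorization has a block of consecutive factors containing $K+2$ synchronizations, then Lemma 5 applies to the product of that block. We can cut the block out and paste in one with the same product and smaller duration.

So every element of $L^*$ has a factorization of duration at most $K+1$. Grouping consecutive local generators into elements of $B^*\times B^*$, which contains the identity, gives
$$L^*=H(\mathcal D)^{2K+3}.$$
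The right-hand side is a finite product of recognizable sets. ∎

### 3.4 Avoidance prevents shortcuts

**Proposition 7.** *If $(W,W)$ avoids $\mathcal D$ for some infinite word $W$, then $L^*$ is not recognizable and $H(\mathcal D)$ does not have the finite power property.*

*Proof.* For $m\ge1$ let $w_m=[z,W[1,m],z]$. We claim that
$$(w_m,w_{m'})\in L^*\iff m=m'.\tag{2}$$
If $m=m'$, use clock generators.

Conversely, take a factorization of $(w_m,w_{m'})$ and call its factors *steps*. By (1), all nonempty components of steps are sound, so there is no repair step. Also by (1), exit and entry states match along each component.

The factorization therefore describes a sequence of pairs of states that begins and ends at $(z,z)$. A clock step leads from $(z,z)$ to $(z,z)$. A transition step leads from $(s,s)$ to $(t,t)$ along a transition of $\mathcal D$. A local step acts on one coordinate only, and either starts from $f$ or ends in $\iota$ in that coordinate.

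Suppose that $f$ occurs in this sequence, for the first time after step $k$. Every local step among the first $k$ then sets its coordinate to $\iota$. So step $k$ is a transition step.

Let $h$ be least such that steps $h,\dots,k$ are all transition steps. They follow a path of $\mathcal D$ from some state $s\neq z$ to $f$, and the pair before step $h$ is $(s,s)$. Hence $h>1$, and step $h-1$ is not a clock step. It must be local, so $s=\iota$. The path is thus accepting, and its label is a pair of factors of $W$. This is a contradiction.

So $f$ never occurs, and every local step sets a coordinate to $\iota$. The only steps that end in $(z,z)$ are then clock steps. Working backwards from the end, all steps are clock steps, and $m=m'$. This proves (2).

If $L^*$ were a finite union of sets $U\times V$, one of them would contain both $(w_m,w_m)$ and $(w_{m'},w_{m'})$ for some $m\ne m'$. It would then contain $(w_m,w_{m'})$, contrary to (2). So $L^*=H(\mathcal D)^*$ is not recognizable. In particular, it is not a finite union of powers of $H(\mathcal D)$. ∎

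## 4. Forcing a Toeplitz word

Throughout, $p\in\{5,7\}$, and $\nu_p$ is the $p$-adic valuation.

The *colours* are $0,1,2,3,4$. Put $\kappa(0)=0$. For $j\ge1$, let $\kappa(j)$ be the element of $\{1,2,3,4\}$ congruent to $j$ modulo 4. Thus $\kappa(j)$ records $j \bmod 4$ and whether $j=0$. Put $c^+=c+1$ for $c<4$, and $4^+=1$. Then $\kappa(j)^+=\kappa(j+1)$ and $c^+\ne c$.

Let $\Sigma_p$ consist of the letters $\langle c,m\rangle$, where $c$ is a colour and $m$ is a nonzero residue modulo $p$. Define $T_p:\mathbb Z\setminus\{0\}\to\Sigma_p$ by
$$T_p(p^jm)=\langle\kappa(j),m\rangle\qquad(p\nmid m).$$
Directly from the definition,
$$T_p(n+s)=T_p(n)\quad\text{whenever }p^k\mid s\text{ and }p^k\nmid n.\tag{3}$$
The alphabet and the word of Theorem 3 are
$$\Sigma=\Sigma_5\times\Sigma_7,\qquad W(n)=(T_5(n),T_7(n))\quad(n\ge1).$$
The *$p$-track* of a word over $\Sigma$ is its projection to $\Sigma_p$.

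**Proposition 8.** *There is a detector $\mathcal F$ such that:*

1. *$(W,W)$ avoids $\mathcal F$;*
2. *if $X,Y\in\Sigma^{\mathbb Z}$ and $(X,Y)$ avoids $\mathcal F$, then every factor of $W$ occurs in both $X$ and $Y$.*

The idea is that two copies of $T_p$, offset by $p^j$, differ only at multiples of $p^j$. A finite automaton can use these differences to locate the multiples of $p^{j+1}$ and check the letters there. One automaton does this for all $j$.

### 4.1 Comparing two shifted copies

Fix $p$ and write $T=T_p$. In a word over $\Sigma_p\times\Sigma_p$, a *mismatch* is an occurrence of a letter whose two components differ. For a colour $c$, we use two further notions.

* The *$c$-tick* is the letter $\tau_c=(\langle c,1\rangle,\langle c,2\rangle)$.
* To obtain the *$c$-reading* of a word, find its first mismatch whose first component has colour $c^+$, and take that component. If there is no such mismatch, the reading is a special symbol $\bot$.

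**Lemma 9.** *Let $d=p^je$ with $p\nmid e$, and let $c=\kappa(j)$. Let $U,V$ be words over $\Sigma_p$, indexed by the same interval of $\mathbb Z$, such that*
$$U(n)=T(n)\ \text{ if }p^{j+1}\nmid n,\qquad V(n)=T(n+d)\ \text{ if }p^{j+1}\nmid n+d .$$
*Put $w(n)=(U(n),V(n))$.*

**(a)** *Mismatches of $w$ occur only at multiples of $p^j$.*

**(b)** *If $m\not\equiv0,-e\pmod p$, then $w(p^jm)=(\langle c,m\rangle,\langle c,m+e\rangle)$. This is a mismatch; call such mismatches ordinary.*

**(c)** *Among any three successive mismatches, at least one is ordinary.*

**(d)** *Suppose $e\equiv1\pmod p$. Then the $c$-ticks occur exactly at the positions congruent to $p^j$ modulo $p^{j+1}$. Between two successive $c$-ticks lies exactly one multiple $n$ of $p^{j+1}$. The $c$-reading of the word between these ticks is $U(n)$ if $U(n)$ has colour $c^+$, and is $\bot$ otherwise.*

*Proof.* Part (a) follows from (3), and (b) from the definition of $T$.

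For (c), suppose that three successive mismatches, at $p^jm_1<p^jm_2<p^jm_3$, are all non-ordinary. Each $m_i$ is congruent to $0$ or $-e$, so two of them are congruent and $m_3\ge m_1+p$. Among $m_1+1,\dots,m_1+p-1$, some integer is congruent to neither $0$ nor $-e$. It gives an ordinary mismatch between the first and the third, a contradiction.

For (d), part (a) allows us to consider only the positions $p^jm$. There are three cases.

* If $m\not\equiv0,-1$, the letter is $(\langle c,m\rangle,\langle c,m+1\rangle)$. It is a $c$-tick exactly when $m\equiv1$. Its first component has colour $c$.
* If $m\equiv-1$, the first component is $\langle c,-1\rangle$. It has colour $c$, and the letter is not a $c$-tick.
* If $m\equiv0$, the letter is $(U(p^jm),\langle c,1\rangle)$. It is not a $c$-tick. It is a mismatch whenever its first component has colour $c^+$.

Only the last case can contribute to a $c$-reading, and (d) follows. ∎

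### 4.2 The detector

Call a sequence $(h_q)$ over $\Sigma_p\cup\{\bot\}$, indexed by an interval of $\mathbb Z$, **$c$-cyclic** if there is an integer $\rho$ such that
$$h_q=\langle c,q-\rho\rangle\quad\text{for all indices }q\not\equiv\rho\pmod p .$$
This property is unaffected by shifting the indices, or by replacing letters of colours other than $c$ with $\bot$. Only the residue of $\rho$ modulo $p$ matters. Consequently, the finite $c$-cyclic words form a regular language, and a bi-infinite sequence is $c$-cyclic if all its factors are.

A nonempty finite word $w$ over $\Sigma_p\times\Sigma_p$ is a **$p$-alarm** if it satisfies (A1) or (A2).

**(A1)** The sequence of first components of $w$ is not $0$-cyclic.

**(A2)** For some colour $c$, all of the following hold:

* the first three mismatches of $w$ are $(\langle c,i\rangle,\langle c,i+1\rangle)$ for $i=1,2,3$, in this order;
* $w=\tau_cw_1\tau_c\cdots\tau_cw_k\tau_c$, where $k\ge1$ and no $w_i$ contains $\tau_c$;
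* the sequence of $c$-readings of $w_1,\dots,w_k$ is not $c^+$-cyclic.

The $p$-alarms form a regular language. For (A2), an automaton guesses $c$, checks the first three mismatches, and remembers the reading of the current block. At the end of each block, it feeds that reading to a deterministic automaton for the $c^+$-cyclic words.

Let $\mathcal F$ accept a pair $(x,y)$ of equally long nonempty words over $\Sigma$ exactly when, for some $p\in\{5,7\}$, the $p$-tracks of $(x,y)$ or of $(y,x)$ form a $p$-alarm.

### 4.3 Proof of Proposition 8

**Part 1.** The $p$-tracks of two equally long factors of $W$, in either order, form a word $w(n)=(T(n),T(n+d))$ for some $d\in\mathbb Z$, with $n$ ranging over an interval. Since $T(n)=\langle0,n\rangle$ for $p\nmid n$, (A1) fails.

Suppose that the first two conditions of (A2) hold for a colour $c$. There are mismatches, so $d\ne0$. Write $d=p^je$ with $p\nmid e$. By Lemma 9(c), one of the first three mismatches is ordinary. Comparing it with Lemma 9(b) gives $c=\kappa(j)$ and $e\equiv1\pmod p$.

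By Lemma 9(d), the readings are the letters $T(qp^{j+1})$ for consecutive integers $q$, with letters of colours other than $c^+$ replaced by $\bot$. For $p\nmid q$ we have $T(qp^{j+1})=\langle c^+,q\rangle$. So the sequence of readings is $c^+$-cyclic, and (A2) fails.

**Part 2.** Fix $p$, and let $U,V$ be the $p$-tracks of $X,Y$. Call $U$ *$k$-correct* if there is an offset $s\in\mathbb Z$ such that
$$U(s+n)=T(n)\quad\text{for all }n\in\mathbb Z\text{ with }p^k\nmid n .$$
We show by induction that $U$ and $V$ are $k$-correct for every $k\ge1$.

Since no alarm of type (A1) occurs, both words are $0$-cyclic. This is the same as being $1$-correct.

Suppose both are $(j+1)$-correct, where $j\ge0$, and put $c=\kappa(j)$. Shift $X$ and $Y$ independently so that $U,V$ satisfy the hypothesis of Lemma 9 with $d=p^j$. The shifted pair still avoids $\mathcal F$.

Consider any factor of $(U(n),V(n))_{n\in\mathbb Z}$ that runs from a $c$-tick to a later $c$-tick. It satisfies the second condition of (A2). It also satisfies the first, by Lemma 9(a), (b) and (d), because $1,2,3\not\equiv0,-1\pmod p$. Since it is not an alarm, its sequence of readings is $c^+$-cyclic.

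By Lemma 9(d), every factor of the sequence $(U(qp^{j+1}))_{q\in\mathbb Z}$ is therefore $c^+$-cyclic. So the whole sequence is $c^+$-cyclic, and for some $\rho$,
$$U\big((\rho+q)p^{j+1}\big)=\langle c^+,q\rangle=T(qp^{j+1})\qquad(p\nmid q).$$
Put $s=\rho p^{j+1}$. We have just shown that $U(s+n)=T(n)$ when $\nu_p(n)=j+1$. When $\nu_p(n)\le j$, we have $U(s+n)=T(s+n)=T(n)$ by (3). Thus $U$ is $(j+2)$-correct. Since $\mathcal F$ is symmetric, so is $V$. This completes the induction.

Now fix $k\ge1$, and let $s_5,s_7$ be offsets witnessing that the two tracks of $X$ are $k$-correct. By (3), $s_p$ may be changed by any multiple of $p^k$. By the Chinese remainder theorem, we may therefore take $s_5=s_7=s$. Then $X(s+n)=W(n)$ for $1\le n<5^k$. As $k$ is arbitrary, $X$ contains every factor of $W$. The same argument applies to $Y$. ∎

## 5. Simulating a counter machine on $W$

We use deterministic machines with two counters, named $n_5$ and $n_7$. A non-halting control state $\ell$, together with the information of which counters are zero, determines an instruction $(\ell',e_5,e_7)$ with $e_p\in\{-1,0,1\}$. The machine moves to $\ell'$ and adds $e_p$ to $n_p$. No instruction decrements a zero counter.

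By Minsky's theorem [13], there is such a machine, with a non-halting initial state $\ell_0$, for which
$$E=\{n:\text{the machine halts from }(\ell_0,n_5,n_7)=(\ell_0,n,0)\}$$
is $\Sigma^0_1$-complete. Fix this machine.

### 5.1 The simulating detector

The detector $\mathcal S_n$ has the states $\iota$, $f$, and all tuples $(\ell,\sigma,\gamma_5,\gamma_7)$, where $\ell$ is a non-halting control state, $\sigma\in\{1,2\}$, and $\gamma_5,\gamma_7$ are colours. In such a state, tape $\sigma$ is *active* and the other tape is *passive*.

Consider a state $(\ell,\sigma,\gamma_5,\gamma_7)$. Let $(\ell',e_5,e_7)$ be the instruction selected at $\ell$ when the zero counters are those $n_p$ with $\gamma_p=0$. Write
$$\lambda=5^{e_5}7^{e_7}=\beta/\alpha$$
with $\alpha,\beta$ coprime positive integers. For every label consisting of $\alpha$ letters on the active tape and $\beta$ letters on the passive tape, this state has the following transitions.

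* A **loop** with that label.
* A **switch** with that label, provided that, for both $p$, the colours on the $p$-track satisfy
$$\begin{aligned}\text{colour of the last passive letter}&\equiv\gamma_p+e_p&&\pmod4,\\ \text{colour of the last active letter}&\equiv\gamma_p+e_p+2&&\pmod4.\end{aligned}\tag{4}$$

The switch leads to $f$ if $\ell'$ is halting. Otherwise it leads to $(\ell',3-\sigma,\gamma_5',\gamma_7')$, where $\gamma'_5,\gamma'_7$ are the colours of the last passive letter of its label.

There is one more transition, $\theta_n$. It leads from $\iota$ to $(\ell_0,1,\kappa(n),0)$ and has label
$$\big(W[1,\ 2\cdot5^n],\ \ W[1,\ 2\cdot5^{n+2}\cdot7^2]\big).$$
Only $\theta_n$ depends on $n$.

**Proposition 10.** *$\mathcal S_n$ accepts some pair of factors of $W$ if and only if $n\in E$.*

### 5.2 Proof of Proposition 10

View a run on a pair of factors of $W$ as two heads moving to the right on $W$, from arbitrary starting points. The *position* of a head is the index of the last letter it has read.

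Suppose the run is in state $(\ell,\sigma,\gamma_5,\gamma_7)$, with the active head at $x$ and the passive head at $y$. We say that it **encodes** the configuration $(\ell,n_5,n_7)$ if, for both $p$,
$$\gamma_p=\kappa(n_p),\qquad\nu_p(x)=n_p,\qquad\nu_p(y)\ge n_p+2.\tag{5}$$

**Initialization.** We claim that after $\theta_n$ the run encodes $(\ell_0,n,0)$, wherever the heads started. It suffices to show the following: if $N$ is even and $W[1,N]$ occurs at positions $s+1,\dots,s+N$ of $W$, then $\nu_p(s+N)=\nu_p(N)$.

This is clear if $s=0$. Otherwise write $s=p^je$ with $p\nmid e$, and suppose that $j\le\nu_p(N)$. Then $2p^j\le N$. One of $m=1,2$ is not congruent to $-e$ modulo $p$. For that $m$, Lemma 9(b) gives $T_p(p^jm)\ne T_p(p^jm+s)$, which contradicts the occurrence. So $\nu_p(s)>\nu_p(N)$, and the claim follows.

**Phases.** Suppose the run encodes $(\ell,n_5,n_7)$. Since $\gamma_p=0$ exactly when $n_p=0$, the detector selects the correct instruction. Put $n_p'=n_p+e_p\geq0$.

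A *phase* consists of $t-1$ loops followed by a switch, for some $t\ge1$. It moves the heads to
$$x'=x+\alpha t,\qquad y'=y+\beta t .$$
The rational number
$$J=\lambda x-y=\lambda x'-y'$$
does not depend on $t$. By (5), $\nu_p(\lambda x)=n'_p<n_p+2\le\nu_p(y)$. Hence
$$\nu_p(J)=n'_p.\tag{6}$$
The switch condition (4) says precisely that, for both $p$,
$$\nu_p(y')\equiv n'_p,\qquad\nu_p(x')\equiv n'_p+2\pmod4.\tag{7}$$

**Every phase is correct.** Assume (7). Then
$$\nu_p(\lambda x')\equiv n'_p+2+e_p\not\equiv n'_p\pmod 4,$$
because $2+e_p\in\{1,2,3\}$. So $\lambda x'$ and $y'$ have different valuations. By (6), the smaller of the two is $n'_p$. It cannot be $\nu_p(\lambda x')$, so
$$\nu_p(y')=n'_p,\qquad\nu_p(\lambda x')\ge n'_p+1 .$$
The inequality gives $\nu_p(x')\ge n'_p$, and (7) improves this to $\nu_p(x')\ge n'_p+2$.

If $\ell'$ is halting, the switch enters $f$. Otherwise it exchanges the roles of the heads and records the colours $\kappa(\nu_p(y'))=\kappa(n'_p)$. The run then encodes $(\ell',n'_5,n'_7)$.

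**Some phase is possible.** The integer $\alpha$ is the product of the primes $p$ with $e_p=-1$. For these primes $n_p\ge1$, so $\alpha$ divides $x$. Choose $k$ so large that
$$x'=2^k\,5^{n'_5+2}\,7^{n'_7+2}>x .$$
Then $t=(x'-x)/\alpha$ is a positive integer. Put $y'=y+\beta t=\lambda x'-J$. We have $\nu_p(\lambda x')=n'_p+2+e_p>n'_p$, so (6) gives $\nu_p(y')=n'_p$. Thus (7) holds. Loops exist for all labels of the required lengths, so this phase can be executed.

**Conclusion.** An accepting run consists of $\theta_n$ followed by phases. By induction, these phases follow the computation of the machine from $(\ell_0,n,0)$. The run enters $f$ only if that computation halts.

Conversely, suppose the computation halts. Start both heads at the beginning of $W$, take $\theta_n$, and execute one phase for each instruction. This is an accepting run on two prefixes of $W$. ∎

### 5.3 Proof of Theorem 3

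Let $\mathcal D_n$ be the union of $\mathcal F$ and $\mathcal S_n$. It depends on $n$ only through $\theta_n$.

If $n\notin E$, then $(W,W)$ avoids $\mathcal D_n$ by Propositions 8(1) and 10.

Let $n\in E$, and suppose that a pair $(X,Y)$ of bi-infinite words avoids $\mathcal D_n$. It avoids $\mathcal F$, so both words contain every factor of $W$, by Proposition 8(2). By Proposition 10, the pair then does not avoid $\mathcal S_n$, a contradiction. Hence $\mathcal D_n$ is unavoidable. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 1.** Apply Section 3 to the detectors $\mathcal D_n$ of Theorem 3, using the same numbering of the states for every $n$.

If $n\in E$, Proposition 6 shows that $L(\mathcal D_n)^*$ is recognizable and that $H(\mathcal D_n)$ has the finite power property. If $n\notin E$, Proposition 7 shows that both statements fail. Each of $L(\mathcal D_n)$ and $H(\mathcal D_n)$ consists of a fixed set together with the transition generator of $\theta_n$.

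It remains to pass to binary alphabets. Take an injective morphism $\varphi:\Gamma^*\to\{0,1\}^*$, and let $\Phi=\varphi\times\varphi$. This is an injective morphism into $C_4$, so it commutes with star, and it preserves and reflects the finite power property.

Regular languages are closed under images and inverse images of morphisms. By Mezei's theorem and injectivity, a set $Z$ is therefore recognizable if and only if $\Phi(Z)$ is. Take $F$, $H$ and $t_n$ to be the images under $\Phi$ of the two fixed sets and of the generator of $\theta_n$. ∎

**Proof of Theorem 2.** If $(A,I)$ has no induced 4-cycle, the problems are decidable by [15].

Otherwise, the four letters of an induced 4-cycle generate a copy of $C_4$. A subset of this copy has the same representing words, and the same powers, in $C_4$ as in $\mathbb M(A,I)$. By Theorem 1, all three problems are $\Sigma^0_1$-hard.

Membership in $\Sigma^0_1$ is known (see [12] for the star problem), and we recall the argument. A recognizable set $L$ has the finite power property if and only if $L^{k+1}\subseteq L^0\cup\dots\cup L^k$ for some $k$. This inclusion is decidable for each $k$.

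For the star problem, induction on length shows that $L^*$ is the unique set $R$ of traces satisfying
$$R=\{1\}\cup(L\setminus\{1\})R .$$
One can enumerate the recognizable sets $R$ and decide this equation for each of them. The search succeeds exactly when $L^*$ is recognizable. ∎

**Corollary 11.** *No computable function of a finite set $L\subseteq C_4$ bounds the size of the minimal automaton of $L^*$ in all cases where $L^*$ is recognizable.*

*Proof.* Such a bound would make the last search finite, and so would decide the star problem for finite sets. ∎
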